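\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Kmin}{\mathcal{K}^{\min}}

\begin{document}

\title{Marginal densities without non-degeneracy assumptions:\\
smoothness and exact tails of polynomial Wiener functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a non-constant element of a finite sum of Wiener chaoses. We prove that its density is smooth outside a finite set. If the highest kernel of $F$, viewed as a polynomial, takes a positive value, the density is asymptotic to $c_0x^{\alpha}(\log x)^{\kappa}e^{-\Lambda(x)}$ as $x\to\infty$, where the energy $\Lambda$ has a convergent Puiseux expansion. In particular we obtain the exact tail of $|F|$ for every such $F$. The main tool is a structure theorem: every finite family of such variables is a polynomial image of one random vector that is non-degenerate in Malliavin's sense. As a consequence, the tail problem of Deuschel, Friz, Jacquier and Violante for scalar marginals of diffusions with a dilation scaling is solved without H\"ormander's condition and without assumptions on the minimizers. Applications to stochastic volatility are given.
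\end{abstract}

\section{Introduction}

Let $X=(X^1,\dots,X^d)$ be a diffusion and let $p$ be the density of one coordinate $X^1_T$ at a fixed time. Suppose that a dilation of $\R^d$, multiplying $X^1$ by $\eps^n$, turns $X$ into a diffusion with noise of size $\eps$. The small noise expansions of Deuschel, Friz, Jacquier and Violante \cite{DFJV1,DFJV2} then give
\begin{equation}\label{old}
p(x)\sim c_0\,x^{1/n-1}\exp\big(-c_1x^{2/n}+c_2x^{1/n}\big)\qquad\text{as }x\to\infty .
\end{equation}
The target must of course be reachable in the associated control problem. Beyond that, four assumptions are made:

\smallskip
\noindent(i) H\"ormander's condition holds;\\
(ii) the control problem has finitely many minimizers;\\
(iii) each minimizer has an invertible deterministic Malliavin matrix;\\
(iv) each minimizer is non-focal.

\smallskip
\noindent To check (ii) and (iv) one usually has to solve a Hamiltonian boundary value problem. Moreover, (ii) and \eqref{old} already fail for L\'evy's area. Our aim is to determine the tail when none of (i)--(iv) is assumed.

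The scaling alone forces $X_T^1$ to be a \emph{Wiener polynomial}, that is, a finite sum $F=\sum_{k\le n}I_k(f_k)$ of multiple Wiener--It\^o integrals (corollary \ref{cor:diff}). We therefore treat all Wiener polynomials. This class also contains the iterated integrals of Brownian motion, the marginals of Hermite processes, and log-prices in polynomial volatility models, Markovian or not. Our main result, theorem \ref{thm:tail}, says that if $f_n(h,\dots,h)>0$ for some $h$, then
\begin{equation}\label{new}
p(x)\sim c_0\,x^{\alpha}(\log x)^{\kappa}\exp\Big(-c_1x^{2/n}+c_2x^{1/n}+\sum_{j=1}^{J}d_jx^{\gamma_j}\Big).
\end{equation}
Here $c_0>0$, $\kappa$ is a non-negative integer, and $\alpha\ge 1/n-1$ and $0<\gamma_j<1/n$ are rational. For diffusions, the sign condition is the reachability of the target. It always holds for $F^2$, so the result for $|F|$ is unconditional. Both the logarithm and the terms $x^{\gamma_j}$ occur, the latter already for $n=3$; see section \ref{sec:ex}.

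A pointwise statement such as \eqref{new} requires regularity of $p$, and with (i) removed there is no hypothesis to provide it. The Malliavin derivative of a Wiener polynomial need not have all negative moments, and $p$ may be unbounded. We prove instead that \emph{every finite family of Wiener polynomials is a polynomial function of one Malliavin non-degenerate vector of multiple integrals} (theorem \ref{thm:structure}). Local questions about the law thereby become questions about a polynomial map between Euclidean spaces. In particular, $p$ is smooth outside a finite set, at whose points it has expansions in rational powers and logarithms. A joint density, when it exists, is smooth outside a proper algebraic set (theorem \ref{thm:reg}).

For $n=2$ the kernel can be diagonalized, and exact tails go back to Zolotarev \cite{Zo} and Beran \cite{Be}. For general $n$, the constant $c_1$ was identified by Borell \cite{Bo}, and Lata\l a \cite{La} proved two-sided tail bounds up to constants in the exponent. Density bounds of that accuracy for certain polynomial diffusions are in \cite{CMP}. The exact tail asymptotics known to us for $n\ge3$ assume that the minimizers are non-degenerate or form a non-degenerate manifold. This is so in finite dimensions \cite{HKP}, and for the results obtainable from the expansions on Wiener space in \cite{BA,KS,TW,DFJV1,IT}. The idea of reducing a degenerate Gaussian Laplace integral to a finite-dimensional one is found in Ellis--Rosen \cite{ER}; finite-dimensional degenerate phases also govern heat kernels at the cut locus \cite{BBN,NS}. In our case the reduced phase depends on $\eps$, so its minima move and may split. We handle this with the integration theory of subanalytic functions \cite{LR,CLR,CM}.

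As for regularity, absolute continuity is due to Shigekawa \cite{Sh}, and the criterion for vectors to Kusuoka \cite{Ku}. Fractional smoothness was proved in \cite{BKZ}, and Herry, Malicet and Poly \cite{HMP} obtained any prescribed number of derivatives for multiple integrals sufficiently close to a Gaussian. Theorem \ref{thm:structure} follows a principle from number theory and algebra: a form either behaves generically or is built from forms of lower degree. See Schmidt \cite{Sc}, Green--Tao \cite{GT}, Ananyan--Hochster \cite{AH} and Erman--Sam--Snowden \cite{ESS}. The closest probabilistic result is that of Kane \cite{Ka}, who decomposes a Gaussian polynomial, up to an error, into polynomials that are jointly anticoncentrated at a prescribed scale. Our decomposition is exact, holds in infinite dimensions, and serves at all scales. To our knowledge, theorem \ref{thm:structure}, smoothness off a finite set, and \eqref{new} are new for general Wiener polynomials of degree $n\geq3$.

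We do not treat joint tails, and we give no closed formula for $c_0,\alpha,\kappa$. The sign condition cannot be dropped (section \ref{sec:gumbel}). In volatility models of degree at least two it holds for the left tail of the log-price, but not for the right one.

Finally, the proof also gives the limit of conditional expectations given $F=x$. This yields a large-strike limit for the Markovian projection (local volatility) of $X^1$, a question studied by De Marco and Friz \cite{DF}, whatever the set of minimizers may be.

\section{The main theorem and its consequences}

Let $W$ be an isonormal Gaussian process over an infinite-dimensional separable real Hilbert space $H$. For Brownian motion, $H$ is the Cameron--Martin space. A \emph{form} of degree $k$ will always mean a symmetric $k$-linear Hilbert--Schmidt form on $H$. These make up a Hilbert space $\cF_k$, with norm $\|\cdot\|$. We identify $f\in\cF_k$ with the polynomial $f(h)=f(h,\dots,h)$. Products of forms are forms, and forms are weakly continuous on bounded sets.

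Let $I_k(f)$ be the multiple integral, normalized by $\E I_k(f)^2=k!\|f\|^2$, and let $\cP_n$ be the space of all
\[
F=\sum_{k=0}^nI_k(f_k),\qquad f_k\in\cF_k .
\]
If $f_n\ne0$, then $F$ has \emph{degree} $n$ and \emph{leading form} $f_n$. We call $\varphi=\sum_kf_k$ the \emph{symbol} of $F$. Writing $\nabla$ for the Fr\'echet derivative, we have the standard facts \cite{Ja,Nu}
\begin{gather}
F(W+h)=\sum_{j=0}^n\frac1{j!}I_j\big(\nabla^j\varphi(h)\big),\qquad\text{so that }\ \varphi(h)=\E F(W+h),\label{shift}\\
\Prob\big(|I_k(f)|>t\|f\|\big)\le C_k\exp(-t^{2/k}/C_k),\label{hyper}\\
I_j(f)I_k(g)-I_{j+k}(fg)\in\cP_{j+k-1}.\label{product}
\end{gather}
Let $D$ be the Malliavin derivative, $D^*$ its adjoint, and $\gamma_G=(\langle DG^i,DG^j\rangle)_{i,j}$ the Malliavin matrix of a vector $G$ of Wiener polynomials. The vector is \emph{non-degenerate} if $1/\det\gamma_G$ has moments of all orders. It then has a density in the Schwartz class \cite[Sec.~2.1]{Nu}.

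The next theorem takes the place of H\"ormander's condition. It is proved in section \ref{sec:structure}.

\begin{theorem}[Structure]\label{thm:structure}
Let $F=(F^1,\dots,F^l)$ have components in $\cP_n$, $n\ge1$. There are a non-degenerate vector $G=(I_{k_1}(g_1),\dots,I_{k_r}(g_r))$, with $1\le k_i\le n$, and a polynomial map $P:\R^r\to\R^l$ such that $F=P(G)$ almost surely.
\end{theorem}

\begin{theorem}[Regularity]\label{thm:reg}
Let $F$ be as in theorem \ref{thm:structure}.

\noindent\textup{(a)} There is a proper algebraic subset $\mathcal E\subset\R^l$ such that either $F\in\mathcal E$ almost surely, or $F$ has a density $p$ which is $C^\infty$ outside $\mathcal E$. For every closed semialgebraic set $K$ disjoint from $\mathcal E$,
\begin{equation}\label{negmom}
\E\big[(\det\gamma_F)^{-q};\,F\in K\big]<\infty\qquad\text{for all }q\ge1 .
\end{equation}
\textup{(b)} If $l=1$ and $F$ is not constant, then $p$ exists and is $C^\infty$ outside a finite set. On each side of each point $x_*$ of this set there is an asymptotic expansion, possibly with all coefficients zero,
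\[
p(x_*\pm s)\sim\sum_{j\ge1}\sum_{k=0}^{r-1}b^{\pm}_{jk}\,s^{j/q-1}(\log s)^k\qquad(s\downarrow0),
\]
for some integer $q\geq1$.
\end{theorem}

\begin{proof}
(a) By Sard's theorem, the critical values of $P$ form a semialgebraic null set. It lies in a proper algebraic set $\mathcal E$. The algebraic set $P^{-1}(\mathcal E)$ is either $\R^r$ or null, so $\Prob(F\in\mathcal E)$ is $1$ or $0$.

A continuous semialgebraic function on a closed semialgebraic set grows at most polynomially \cite[Prop.~2.6.2]{BCR}. Apply this to $1/\det(dP\,dP^{T})$ on $P^{-1}(K)$. Since
\[
\gamma_F=dP(G)\,\gamma_G\,dP(G)^T\ \ge\ \lambda_{\min}(\gamma_G)\,dP(G)\,dP(G)^T,
\]
we get \eqref{negmom}. Let $\chi$ be smooth and supported in a closed ball disjoint from $\mathcal E$. By \eqref{negmom}, repeated Malliavin integration by parts gives $|\E[\chi(F)\partial^\beta\tau(F)]|\le C_\beta\|\tau\|_\infty$ for all test functions $\tau$ and all multi-indices $\beta$. Hence the law has a smooth density outside $\mathcal E$.

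(b) Here $\mathcal E$ is finite and $P$ is not constant, so $p$ exists. The law of $G$ has a Schwartz density, and so extends to a smooth density on $\R\mathrm P^r$. By Hironaka's theorem \cite{Hi} there is a composition of blow-ups $\pi:\mathcal X\to\R\mathrm P^r$, with $\mathcal X$ compact, having two properties. First, $P\circ\pi$ extends to an analytic map $\mathcal X\to\R\mathrm P^1$. Second, near each point of the fibre over $x_*$ there are coordinates $y$ in which $P\circ\pi=x_*\pm y^{\mu}$ and the Jacobian of $\pi$ is a monomial $y^\nu$ times a unit.

Near $x_*$, the law of $F$ is thus a finite sum of images of measures $|y^\nu|\tau(y)\,dy$, $\tau\in C_c^\infty$, under maps $x_*\pm y^\mu$. These images have expansions of the stated kind \cite[Ch.~7]{AGV}. Indeed, on each orthant, integration by parts shows that the Mellin transform $\lambda\mapsto\int |y^{\mu}|^\lambda|y^{\nu}|\tau\,dy$ is meromorphic, with poles of order at most $r$ in some set $-\frac1q\mathbb N$, and decays rapidly in vertical strips. Mellin inversion gives the expansion.
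\end{proof}

We also need a finite-dimensional Laplace method for phases that depend on the small parameter. Below, ``subanalytic'' means globally subanalytic. A function is \emph{constructible} if it is a polynomial in subanalytic functions and in logarithms of positive subanalytic functions. We use three known results.

\smallskip
\noindent(S1) A subanalytic function of one variable has convergent Puiseux expansions at $0^+$ and at $+\infty$.

\noindent(S2) If a subanalytic function $u(z,t)$ is integrable in $z$ for every $t$, then $\int u(z,t)\,dz$ is constructible \cite{CLR,CM}.

\noindent(S3) The domain of a subanalytic function $u(s,\eps)$ splits into finitely many subanalytic cells, on each of which $u=b(s)|\eps-\vartheta(s)|^{q}w(s,\eps)$. Here $q$ is rational, $b$ and $\vartheta$ are subanalytic, and $w$ lies between two positive constants \cite{LR}.

\begin{lemma}\label{lem:laplace}
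Let $\Sph$ be the unit sphere of $\R^N$, $N\ge2$, and let $\Sigma\subset\Sph$ be compact, non-empty and semialgebraic. Let $S(\theta,\eps)$ be real-analytic near $\Sigma\times\{0\}$, and put $m(\eps)=\min_\Sigma S(\cdot,\eps)$. Assume that all minimizers of $S(\cdot,0)$ are interior points of $\Sigma$. Then $m$ has a convergent Puiseux expansion at $0^+$. Moreover, there are a rational $\beta\in[0,N-1]$ and an integer $\kappa\ge0$ such that the measures
\[
\eps^{-\beta}|\log\eps|^{-\kappa}\,e^{-(S(\theta,\eps)-m(\eps))/\eps^2}\,1_\Sigma(\theta)\,d\theta
\]
converge weakly, as $\eps\downarrow0$, to a non-zero finite measure $\nu$ carried by the minimizers of $S(\cdot,0)$.
\end{lemma}

\begin{proof}
For $\eps$ in a small interval $(0,\eps_0)$, the functions $m$ and $g=(S-m)/\eps^2\geq0$ are subanalytic. So the first claim is (S1). For a polynomial $\tau$, write
\begin{equation}\label{layer}
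\int_\Sigma\tau e^{-g}\,d\theta=\int_0^\infty e^{-s}v_\tau(s,\eps)\,ds,\qquad v_\tau(s,\eps)=\int_{\Sigma\cap\{g(\cdot,\eps)\le s\}}\tau\,d\theta .
\end{equation}
The functions $v_\tau$ are constructible by (S2). Put $v=v_1$. For small $\eps$ the minimum of $S(\cdot,\eps)$ is interior, and the Hessian is bounded. Hence
\begin{equation}\label{vlow}
v(s,\eps)\ge c\,\eps^{N-1}\qquad(s\ge1).
\end{equation}

We look for a majorant of $v$. Let $\Omega=\{s>s_0,\ 0<\eps<s^{-L}\}$, where $s_0$ and $L$ will be increased finitely many times. For a given subanalytic $u$ we may assume that $\Omega$ lies in one cell of (S3). Applying (S1) to $b$ and $\vartheta$, we may further assume that on $\Omega$ either $u=0$ or $|u|\asymp s^{t}\eps^{q}$ with $t,q$ rational. In the second case $\log|u|-t\log s-q\log\eps$ is subanalytic, because the logarithm is subanalytic on compact subsets of $(0,\infty)$. Consequently, on $\Omega$,
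\[
v=\sum_{(i,j)\in\mathcal I}u_{ij}(s,\eps)\,(\log s)^i\,|\log\eps|^j,\qquad |u_{ij}|\asymp s^{t_{ij}}\eps^{q_{ij}},
\]
with subanalytic $u_{ij}$. The finite set $\mathcal I$ is non-empty by \eqref{vlow}. Define
\[
\beta=\min q_{ij},\qquad\kappa=\max\{j:q_{ij}=\beta\},\qquad\omega(\eps)=\eps^\beta|\log\eps|^\kappa .
\]
For $s>s_0$, the ratio $v/\omega$ tends to $\sum_ib_i(s)(\log s)^i$, where $i$ runs over the indices with $q_{i\kappa}=\beta$, and $|b_i(s)|\asymp s^{t_{i\kappa}}$. As $s\to\infty$ one term dominates the others, so this limit is non-zero for large $s$. Boundedness of $v$ and \eqref{vlow} then give $0\le\beta\le N-1$.

We claim that $v\le C(1+s)^C\omega(\eps)$ for all $s>0$ and all small $\eps$. On $\Omega$ this follows from the formula for $v$. If $\eps\ge s^{-L}$, then $v\le C\le Cs^{L\beta}\eps^\beta$. For $s\le s_0$, use monotonicity in $s$.

For fixed $s$, (S1) shows that $v_\tau(s,\cdot)$ either vanishes near $0$ or is asymptotic to some $c\,\eps^q|\log\eps|^j$. Since $|v_\tau|\le v\sup_\Sigma|\tau|$, the ratio $v_\tau/\omega$ has a finite limit. By dominated convergence, \eqref{layer} divided by $\omega$ converges, and the limit is positive for $\tau=1$. Polynomials are dense in $C(\Sigma)$, which proves weak convergence. Away from the minimizers of $S(\cdot,0)$ the measures are exponentially small.
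\end{proof}

Now let $F$ be real-valued, of degree $n\geq1$, with symbol $\varphi$. Define the \emph{energy}
\[
\Lambda(x)=\inf\big\{\tfrac12\|h\|^2:\ \varphi(h)=x\big\}.
\]
Our only assumption is that $f_n$ takes a positive value. Equivalently,
\begin{equation}\tag{K}\label{K}
\mathcal K:=\{h\in H:\ f_n(h)=1\}\ne\varnothing .
\end{equation}
By weak continuity, $\frac12\|h\|^2$ attains its minimum $c_1>0$ over $\mathcal K$ on a compact set $\Kmin$.

\begin{theorem}[Tails]\label{thm:tail}
Let $F$ be a Wiener polynomial of degree $n\geq1$ satisfying \eqref{K}, and let $p$ be the density given by theorem \ref{thm:reg}.

\noindent\textup{(a)} There are $c_0>0$, a rational $\alpha\ge1/n-1$ and an integer $\kappa\ge0$ such that, as $x\to\infty$,
\[
p(x)\sim c_0\,x^{\alpha}(\log x)^{\kappa}e^{-\Lambda(x)},\qquad \Prob(F>x)\sim\frac{n}{2c_1}\,x^{1-2/n}p(x).
\]
\textup{(b)} For large $x$, the function $x^{-2/n}\Lambda(x)$ is a convergent power series in $x^{-1/q}$ for some integer $q\geq1$, and
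\[
\Lambda(x)=c_1x^{2/n}-c_2x^{1/n}+o(x^{1/n}),\qquad c_2=\frac{2c_1}{n}\max_{\Kmin}f_{n-1}.
\]
In particular \eqref{new} holds, with a modified $c_0$.

\noindent\textup{(c)} There is a probability measure $\varpi$ on $\Kmin$ such that, for every Wiener polynomial $\Gamma=\sum_{k\le j}I_k(g_k)$, the continuous version of the conditional expectation satisfies
\[
\lim_{x\to\infty}x^{-j/n}\,\E[\Gamma\mid F=x]=\int g_j\,d\varpi .
\]
\end{theorem}

\begin{proof}
Dividing $F$ by a positive constant, we may assume $\max_{\|h\|\le1}f_n(h)=1$, so that $c_1=\frac12$. Put $x=\eps^{-n}$ and $Y=\eps^nF$. The density of $Y$ at $1$ is $\eps^{-n}p(\eps^{-n})$.

Constants $C_n$ depend only on $n$. We shall choose, in this order, a small $\rho=\rho(n)$, a small $\delta=\delta(n)$, a finite-dimensional subspace $V$, and a small $\eps_0$. It is important that the $C_n$ do not depend on $V$.

\medskip\noindent\emph{Step 1: a polynomial in the radial variable.}
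For $a=(a',a_n)\in\R^n\times\R$, with $a'=(a_0,\dots,a_{n-1})$, put $Q_a(r)=\sum_{i=0}^na_ir^i$. Let
\[
\mathcal O=\{a:\ |a'|\le3\rho,\ \tfrac14\le a_n\le2\}.
\]
Fix $\rho\in(0,1)$ so small that the following hold.

\smallskip
\noindent(Q1) For $a\in\mathcal O$ and $y\in[\frac12,2]$, the equation $Q_a(r)=y$ has exactly one positive root. It lies in $[\frac18,16]$, and $Q_a'>0$ there.

\noindent(Q2) If $|a'|\le\rho$, $a_n\le\frac34$ and $0\le r\le1+\rho$, then $Q_a(r)<\frac78$.

\smallskip
\noindent Let $r(a)$ be the root for $y=1$, and put $U(a)=\frac12r(a)^2$. The function $U$ is analytic near the convex set $\mathcal O$, where $U,U',U''$ are bounded by $C_n$. Also $U(0,a_n)=\frac12a_n^{-2/n}$.

Choose $V\subset H$ of finite dimension $N\ge2$, containing a point $\theta^*\in\Kmin$, such that $f_n$ is within $\delta$, in $\cF_n$, of its composition with the orthogonal projection onto $V$. Let $\Sph$ be the unit sphere of $V$. Split $W$ into a standard Gaussian vector $\xi\in V$ and an independent isonormal process $W'$ over $V^\perp$. Then $F=F(\xi,W')$ is a polynomial in $\xi$. Put
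\[
\psi(v+u)=\E F(v,W'+u),\qquad v\in V,\ u\in V^\perp .
\]
This is a finite sum of forms, and $\varphi(h)=\E\psi(h+\xi)$. Hence $\varphi-\psi$ has degree at most $n-2$.

For $\theta\in\Sph$ and $u\in V^\perp$, define $a=a(\theta,\eps,u)$ by
\[
\psi_\eps(r\theta+u)=Q_a(r),\qquad\text{where }\psi_\eps(h)=\eps^n\psi(h/\eps).
\]
It is polynomial in $(\theta,\eps,u)$. At $\eps=0$, the coefficient $a_i$ is $\binom ni$ times $f_n$ evaluated at $i$ copies of $\theta$ and $n-i$ copies of $u$. The restriction of $f_n$ to $V^\perp$ in any one argument has norm at most $\delta$. So, if $\eps_0$ is small,
\begin{equation}\label{small}
a_n=f_n(\theta),\qquad|a'|+\sum_{j\ge1}\|\nabla_u^ja\|\le C_n\delta\le\rho/2\qquad(\|u\|\le1,\ |\eps|\le\eps_0).
\end{equation}

Write $\eps\xi=R\Theta$ with $R>0$ and $\Theta\in\Sph$. By \eqref{shift}, applied in $W'$, we have $Y=Q_{A(\Theta)}(R)$, where the random coefficient vector $A(\theta)=A(\theta,\eps;W')$ satisfies
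\begin{equation}\label{Ashift}
A(\theta,\eps;W'+u/\eps)=a+\Delta,\qquad\Delta=\sum_{j=1}^n\eps^jJ_j,\qquad J_j=\frac1{j!}I_j\big(\nabla_u^ja\big).
\end{equation}
The last component of $\Delta$ is zero. Let $M=\max_j|J_j|^{1/j}$. By \eqref{hyper} and \eqref{small},
\begin{equation}\label{Mtail}
\Prob(M>t)\le C_n\exp\big(-t^2/(C_n\delta^{2/n})\big).
\end{equation}

\medskip\noindent\emph{Step 2: the reduced energy.}
Let $f_n(\theta)>\frac14$. By \eqref{small}, for small $\delta$ the function $u\mapsto U(a(\theta,\eps,u))$ has gradient and Hessian of norm at most $\frac12$ on the unit ball of $V^\perp$. Hence the equation
\begin{equation}\label{crit}
u=-U'(a)\nabla_ua
\end{equation}
has a unique solution $u(\theta,\eps)$ in this ball, by the contraction principle. It is analytic by the implicit function theorem. By convexity it attains
\[
S(\theta,\eps)=\min_{\|u\|\le1}\big\{U(a(\theta,\eps,u))+\tfrac12\|u\|^2\big\}.
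\]
Thus $S$ is analytic, and $|S-\frac12f_n(\theta)^{-2/n}|\le C_n\delta$. Let $\Sigma=\{\theta\in\Sph:f_n(\theta)\ge\frac12\}$. Since $f_n(\theta^*)=1$, all minimizers of $S(\cdot,0)$ on $\Sigma$ satisfy $f_n>\frac34$. So lemma \ref{lem:laplace} applies.

We claim that
\begin{equation}\label{mmin}
m(\eps):=\min_\Sigma S(\cdot,\eps)=\min\big\{\tfrac12\|h\|^2:\ \psi_\eps(h)=1\big\}.
\end{equation}
Every $\theta\in\Sigma$ and $\|u\|\le1$ give a solution $h=r(a)\theta+u$ of $\psi_\eps(h)=1$, with $\frac12\|h\|^2=U(a)+\frac12\|u\|^2$. Conversely, let $h=r\theta+u$ solve $\psi_\eps(h)=1$ with $\frac12\|h\|^2\le S(\theta^*,\eps)$. Then
\[
r^2+\|u\|^2\le1+C_n\delta,\qquad r^nf_n(\theta)\ge1-C_n\delta .
\]
As $f_n(\theta)\le1$, this forces $\|u\|\le1$ and $\theta\in\Sigma$, and then $r=r(a)$ by (Q1). This proves \eqref{mmin}. In particular $m(0)=\frac12$.

This step used only that $\psi$ has leading form $f_n$. It therefore applies to $\varphi$ as well, and represents $\eps^2\Lambda(\eps^{-n})$ in the same way. So this function has a convergent Puiseux expansion. The coefficient vectors for $\varphi$ and $\psi$ differ by $O(\eps^2)$, and $U$ is Lipschitz. Hence $\Lambda(\eps^{-n})-m(\eps)/\eps^2$ is a bounded Puiseux series, and
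\begin{equation}\label{samem}
\Lambda(\eps^{-n})-m(\eps)/\eps^2\quad\text{has a finite limit as }\eps\downarrow0 .
\end{equation}
By weak compactness of the unit ball,
\[
\max_{\|h\|\le r}\varphi(h)=r^n+r^{n-1}\big(\max_{\Kmin}f_{n-1}+o(1)\big)\qquad(r\to\infty).
\]
For large $x$, the number $\sqrt{2\Lambda(x)}$ is the least $r$ at which the left side reaches $x$. Thus $\sqrt{2\Lambda(x)}=x^{1/n}-\frac1n\max_{\Kmin}f_{n-1}+o(1)$, which completes the description of $\Lambda$ in (b).

\medskip\noindent\emph{Step 3: localization.}
Choose smooth functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\chi_0=0$ on $(-\infty,\frac12]$ and $\chi_0=1$ on $[\frac34,\infty)$;
\item $\chi_1(a')=1$ for $|a'|\le\rho$ and $\chi_1(a')=0$ for $|a'|\ge2\rho$;
\item $\chi_2$ has compact support in $(0,\infty)$ and equals $1$ on $[\frac18,16]$;
\item $\chi_3$ is supported in $[\frac78,2]$ and equals $1$ near $1$.
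\end{itemize}
Let $A'$ denote the first $n$ components of $A$, and set
\[
\chi=\chi_0(f_n(\Theta))\,\chi_1(A'(\Theta))\,\chi_2(R),\qquad\Xi=(1-\chi)\chi_3(Y).
\]
Near $1$, the law of $Y$ is $\E[\chi;Y\in dy]+\E[\Xi;Y\in dy]$. We show that the second part is negligible.

Suppose $\chi_3(Y)\ne0$, $|A'(\Theta)|\le\rho$ and $R\le1+\rho$. Then $f_n(\Theta)>\frac34$ by (Q2), and $R\in[\frac18,16]$ by (Q1), so $\chi=1$. Therefore $\Xi\ne0$ requires $R>1+\rho$ or $|A'(\Theta)|>\rho$. By \eqref{small} and \eqref{Ashift} with $u=0$, the latter implies $\eps M\ge\rho/(2n)$. Since $\Theta$ is independent of $W'$, the Gaussian tail of $R$ and \eqref{Mtail} give, for small $\delta$,
\[
\Prob(\Xi\ne0)\le Ce^{-(1+\rho)/(2\eps^2)}.
\]
The variable $\Xi$ is a fixed smooth function, with polynomially bounded derivatives, of $\eps$, $\eps\xi$ and finitely many variables $\eps^jI_j(g)$. So $D\Xi$ is bounded in every $L^q$, uniformly in $\eps$. It vanishes almost surely on $\{\Xi=0\}$.

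Fix a smooth function $\zeta$ that equals $1$ near $+\infty$ and is supported in a closed half-line disjoint from $\mathcal E$. By \eqref{negmom}, the field $Z=\zeta(F)DF/\|DF\|^2$ lies in all Malliavin--Sobolev spaces. For small $\eps$ we have $\Xi\zeta(F)=\Xi$, and so
\[
\E[\Xi\,\tau'(F)]=\E\big[\tau(F)\,(\Xi\,D^*Z-\langle D\Xi,Z\rangle)\big],\qquad\tau\in C_b^1(\R).
\]
By H\"older's inequality, the density of $\E[\Xi;F\in dx]$ is at most $C_q\Prob(\Xi\ne0)^{1/q}$ for every $q>1$. Taking $q$ close to $1$, we find that $\E[\Xi;Y\in dy]$ has density at most
\begin{equation}\label{rest}
Ce^{-(1+\rho/2)/(2\eps^2)}.
\end{equation}

\medskip\noindent\emph{Step 4: integration over $W'$.}
Use polar coordinates for $\eps\xi$ and substitute $y=Q_{A(\theta)}(r)$. By (Q1), the measure $\E[\chi;Y\in dy]$ has a continuous density near $1$. Its value at $1$ is
\begin{equation}\label{main}
(2\pi\eps^2)^{-N/2}\int_\Sigma\chi_0(f_n(\theta))\,\E\big[w(A(\theta))\,e^{-U(A(\theta))/\eps^2}\big]\,d\theta,\qquad w(a)=\frac{\chi_1(a')\,r(a)^{N-1}}{Q_a'(r(a))}.
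\end{equation}
The integrand is understood to be zero where $\chi_1=0$.

For each $\theta$, shift $W'$ by $u/\eps$, with $u=u(\theta,\eps)$. Equation \eqref{crit} gives $W'(u)=-U'(a)J_1$. By the Cameron--Martin formula and \eqref{Ashift}, the expectation in \eqref{main} equals $e^{-S(\theta,\eps)/\eps^2}B(\theta,\eps)$, where
\[
B(\theta,\eps)=\E\big[w(a+\Delta)e^{-\mathcal R}\big],\qquad\mathcal R=\eps^{-2}\big\{U(a+\Delta)-U(a)-\eps U'(a)J_1\big\}.
\]
Where $w(a+\Delta)\ne0$, both $a$ and $a+\Delta$ lie in $\mathcal O$, and
\[
|\mathcal R|\le C_nM^2 .
\]
Indeed, if $\eps M\le1$, then $|\Delta|\le n\eps M$ and $|\Delta-\eps J_1|\le n\eps^2M^2$, and Taylor's formula applies. If $\eps M>1$, then $|\mathcal R|\le C_n\eps^{-2}(1+\eps M)\le2C_nM^2$. By \eqref{Mtail}, for small $\delta$ the variables $w(a+\Delta)e^{-\mathcal R}$ are bounded in $L^4$, uniformly in $\theta$ and $\eps$.

The $J_j$ are continuous in $(\theta,\eps)$ with values in $L^2$. By uniform integrability, as $(\theta,\eps)\to(\theta_0,0)$,
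\[
B(\theta,\eps)\to B_0(\theta_0):=w(a)\,\E\exp\big(-U'(a)J_2-\tfrac12U''(a)[J_1,J_1]\big).
\]
The right side is evaluated at $(\theta_0,0)$, with $J_2=0$ if $n=1$. Hence $B_0$ is continuous and $B(\cdot,\eps)\to B_0$ uniformly on $\Sigma$. Also $B_0>0$, since $|a'|\le\rho/2$.

\medskip\noindent\emph{Step 5: conclusion.}
By lemma \ref{lem:laplace}, the quantity \eqref{main} is asymptotic to
\[
(2\pi)^{-N/2}\Big(\int B_0\,d\nu\Big)\,\eps^{\beta-N}|\log\eps|^{\kappa}\,e^{-m(\eps)/\eps^2}.
\]
Since $m(\eps)\to\frac12$, the term \eqref{rest} is negligible. Together with \eqref{samem}, this proves the formula for $p$, with
\begin{equation}\label{alpha}
\alpha=\frac{N-\beta}{n}-1\ \ge\ \frac1n-1 .
\end{equation}
The formula for $\Prob(F>x)$ follows from l'H\^opital's rule, because $\Lambda'(x)\sim\frac{2c_1}nx^{2/n-1}$ by (b).

For (c), note first that $\E[\Gamma;F\in dx]$ has a smooth density outside $\mathcal E$, by the argument of theorem \ref{thm:reg}. Repeat steps 3 and 4 with the extra factor $\eps^j\Gamma$. Its Malliavin--Sobolev norms are bounded, so \eqref{rest} is unchanged. After the substitution and the shift in step 4, the factor becomes
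\[
\eps^j\,\Gamma\big(r(a+\Delta)\theta/\eps,\ W'+u/\eps\big).
\]
On $\{w(a+\Delta)\ne0\}$ it is bounded in every $L^q$. By \eqref{shift}, it tends in probability to $g_j(h(\theta_0))$, where $h(\theta)=r(a)\theta+u$ at $\eps=0$. By \eqref{mmin}, $h(\theta)\in\Kmin$ on the support of $\nu$. So (c) holds with $\varpi$ the normalized image of $B_0\,d\nu$ under $h$.
\end{proof}

\begin{remark}[No assumption for $|F|$]
If $F$ has degree $n\ge1$, then $F^2$ has leading form $f_n^2$ by \eqref{product}, and so satisfies \eqref{K}. Hence the density of $|F|$ has the form \eqref{new} for every non-constant Wiener polynomial. If $n$ is odd, the theorem applies to both $F$ and $-F$.
\end{remark}

\begin{remark}[The non-degenerate case]
Suppose that $S(\cdot,0)$ has finitely many minimizers, all with non-degenerate Hessian. Then $m$ is the minimum of finitely many analytic functions, $\beta=N-1$ and $\kappa=0$. We recover \eqref{old}.
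\end{remark}

\subsection{Corollary on diffusions with a scaling}

Consider $dX=b(X)\,dt+\sigma(X)\,dW$ in $\R^d$, with smooth coefficients and a deterministic starting point. Fix positive integers $n_1,\dots,n_d$ and put $\delta_\eps=\operatorname{diag}(\eps^{n_1},\dots,\eps^{n_d})$. Then $X^\eps=\delta_\eps X$ solves
\[
dX^\eps=b_\eps(X^\eps)\,dt+\eps\,\sigma_\eps(X^\eps)\,dW,\qquad b_\eps=\delta_\eps\, b\circ\delta_\eps^{-1},\quad\sigma_\eps=\eps^{-1}\delta_\eps\,\sigma\circ\delta_\eps^{-1}.
\]
We say that $X$ \emph{has a scaling} if, as $\eps\downarrow0$, the coefficients $b_\eps,\sigma_\eps$ converge locally uniformly, with all derivatives, to some $b_0,\sigma_0$. The Langevin and Heisenberg examples of \cite{DFJV1} and the Stein--Stein model of \cite{DFJV2} are of this kind. Let $\phi(h)$ solve $d\phi=b_0(\phi)\,dt+\sigma_0(\phi)\,dh$ with $\phi_0=0$.

\begin{corollary}\label{cor:diff}
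Assume that $X$ has a scaling and that $\phi^1_T(h)=1$ for some $h\in H$. Then theorems \ref{thm:reg} and \ref{thm:tail} apply to $F=X_T^1$, with $n=n_1$ and $f_n=\phi_T^1$. Moreover, the local variance satisfies
\[
\lim_{x\to\infty}x^{2/n-2}\,\E\big[\,|\sigma^1(X_T)|^2\ \big|\ X_T^1=x\big]=\int|\sigma_0^1(\phi_T(h))|^2\,\varpi(dh).
\]
\end{corollary}

\begin{proof}
Give the $i$-th coordinate weight $n_i$. If a multi-index $\mu$ has weight $k>n_i$, then
\[
\partial^\mu b^i(z)=\eps^{k-n_i}(\partial^\mu b_\eps^i)(\delta_\eps z)\to0 .
\]
So $b^i$ is a polynomial of weight at most $n_i$. In the same way, the row $\sigma^i$ is polynomial of weight at most $n_i-1$.

The coordinates of weight $k$ therefore solve a linear equation with constant coefficients, forced by polynomials in the coordinates of lower weight. Time integrals preserve $\cP_k$, and It\^o integrals map $\cP_{k-1}$ into $\cP_k$. Variation of constants and induction on $k$ give $X_t^i\in\cP_{n_i}$.

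The same induction gives $X_t^\eps(W+h/\eps)\to\phi_t(h)$ in every $L^q$, uniformly in $t\le T$. By \eqref{shift}, the kernel of order $n_i$ of $X^i_T$ is thus $\phi_T^i$, and \eqref{K} holds. For the last claim, take $\Gamma=|\sigma^1(X_T)|^2\in\cP_{2n-2}$ in theorem \ref{thm:tail}(c).
\end{proof}

\subsection{Corollary on polynomial volatility models}

Let $W$ be a multi-dimensional Brownian motion. Consider the log-price
\[
L=-\frac12\int_0^T\sigma_t^2\,dt+\int_0^T\sigma_t\,dW_t^1 ,
\]
where $\sigma$ is progressively measurable, $\sigma_t\in\cP_k$, and $\int_0^T\E\sigma_t^2\,dt<\infty$. Assume that $\sigma_t$ has degree exactly $k\ge2$ for a set of times of positive measure. Any correlation and any number of factors are allowed. Examples are the quintic Ornstein--Uhlenbeck model \cite{AIL}, polynomials of Gaussian Volterra processes, and linear functionals of the truncated Brownian signature. Let $v(x)=\sqrt T\sigma_{BS}$ be the total implied volatility of the put on $e^L$ with strike $e^{-x}$.

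\begin{corollary}
Theorems \ref{thm:reg} and \ref{thm:tail} apply, with $n=2k$, to $\int_0^T\sigma_t^2\,dt$ and to $-L$. If $\Lambda$ is the energy of $-L$, then
\[
v(x)=\sqrt{2x+2\Lambda(x)}-\sqrt{2\Lambda(x)}+O\big(x^{-1/(2k)}\log x\big)\qquad\text{as }x\to\infty .
\]
\end{corollary}

\begin{proof}
Let $s_t$ be the kernel of order $k$ of $\sigma_t$. The integrated variance lies in $\cP_{2k}$, and its kernel of order $2k$ is $\int_0^Ts_t(h)^2dt$. This is non-negative and not identically zero. The stochastic integral has degree at most $k+1<2k$. So \eqref{K} holds in both cases.

The put price divided by the strike lies between $(1-e^{-1})\Prob(-L>x+1)$ and $\Prob(-L>x)$. Its logarithm is therefore $-\Lambda(x)+O(\log x)$.

Put $z=x/v-v/2$, so that $v=\sqrt{2x+z^2}-z$. With $\mathcal N$ the normal distribution function, the corresponding Black--Scholes ratio is
\[
\mathcal N(-z)-e^x\mathcal N\big(-\sqrt{2x+z^2}\big).
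\]
It decreases in $z$. For $1\le z\le\sqrt x/4$, Mills' inequalities show that it is comparable to $z^{-1}e^{-z^2/2}$. Since $\Lambda(x)\asymp x^{1/k}$, the implied value of $z$ lies in this range for large $x$, and $z^2=2\Lambda(x)+O(\log x)$. The claim follows because $v$ is $1$-Lipschitz in $z\geq0$.
\end{proof}

\section{Indecomposable forms and Malliavin non-degeneracy}\label{sec:structure}

We now prove theorem \ref{thm:structure}. Only the standard facts recalled at the start of section 2 are used.

\begin{definition}
A form of degree $n\ge1$ is \emph{decomposable} if it is a finite sum of products of two forms of positive degree. Otherwise it is \emph{indecomposable}.
\end{definition}

In degree one, only $0$ is decomposable. In degree two, decomposable means of finite rank, and a quadratic form of infinite rank is injective, as an operator, on subspaces of arbitrarily large dimension. The next proposition is the analogue in every degree. Its first step adapts an argument of Schmidt \cite{Sc}. The additional point here is that the factors must be Hilbert--Schmidt, so that they define multiple integrals.

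\begin{proposition}\label{prop:subspaces}
Let $f\in\cF_n$, $n\ge2$, be indecomposable. For every $N$ there are linear maps $A_2,\dots,A_n:\R^N\to H$ and $c>0$ such that
\begin{equation}\label{elliptic}
\|f(\cdot,A_2t_2,\dots,A_nt_n)\|\ge c\,|t_2|\cdots|t_n|\qquad\text{for all }t_2,\dots,t_n\in\R^N .
\end{equation}
\end{proposition}

\begin{proof}
Fix an orthonormal basis $(e_j)$ of $H$. It gives coordinates on $E=H^{n-1}$. Define $T:E\to H$ by $T(w)=f(\cdot,w_2,\dots,w_n)$.

Call a real-analytic function on an open subset of a Hilbert space \emph{admissible} if all its derivatives, at every point, are Hilbert--Schmidt. A form on $\R^k\oplus E'$ is a polynomial in the first $k$ coordinates whose coefficients are forms on $E'$. Admissibility is therefore preserved by the following operations:
\begin{itemize}
\item taking a partial derivative;
\item substituting admissible functions on $E'$ for the first $k$ coordinates;
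\item solving an equation $g=0$ for one coordinate $z$, near a zero at which $\partial_zg\ne0$.
\end{itemize}
In the last two cases, each homogeneous Taylor term of the result is obtained from Taylor coefficients of the data by finitely many sums, products and scalar multiplications.

A \emph{sheet of codimension $k$} is a graph $\{(\chi(w'),w'):w'\in B\}$ of the following kind. The splitting $E=\R^k\oplus E'$ singles out any $k$ coordinates, $B$ is an open ball of $E'$, and $\chi:B\to\R^k$ is Lipschitz with admissible components.

\medskip\noindent\emph{Step 1: $T$ does not vanish identically on any sheet.}
Suppose that it does, and let $w^0$ be a point of the sheet. Write $w=w^0+u$ with $u=(z,u')\in\R^k\oplus E'$. Near $w^0$ the sheet is given by $z=\tilde\chi(u')$, where $\tilde\chi(0)=0$. Expand the polynomial
\[
\Psi(y,u)=\langle y,T(w^0+u)\rangle=\sum_\mu\Psi_\mu(y,u')\,z^\mu,\qquad y\in H.
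\]
The sum is finite, and each $\Psi_\mu$ is admissible and linear in $y$. Since $\Psi$ vanishes at $z=\tilde\chi(u')$,
\[
\Psi(y,u)=\sum_{\mu\ne0}\Psi_\mu(y,u')\,\big(z^\mu-\tilde\chi(u')^\mu\big).
\]
In each term, both factors are admissible and vanish at the origin of $H\oplus E$. So the homogeneous Taylor term of degree $n$ of $\Psi$ is a decomposable form on $H\oplus E=H^n$. That term is $f(y,u_2,\dots,u_n)$. Restricting to the diagonal of $H^n$ shows that $f$ is decomposable, a contradiction.

\medskip\noindent\emph{Step 2: for every $k$, countably many sheets of codimension $k$ cover $T^{-1}(0)$.}
This is clear for $k=0$. Consider a sheet of codimension $k$. By step 1, for some $y\in H$ the admissible function
\[
g(w')=\langle y,T(\chi(w'),w')\rangle
\]
is not identically zero on $B$. As $g$ is analytic and $B$ is connected, at each point some iterated partial derivative of $g$ is non-zero. Hence each zero of $g$ lies in one of the countably many sets
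\[
\{\partial^\mu g=0,\ \partial_j\partial^\mu g\ne0\}.
\]
By the implicit function theorem, such a set is locally the graph of a Lipschitz admissible function expressing the $j$-th coordinate through the others. Substituting that function into $\chi$ gives a sheet of codimension $k+1$. By separability, countably many of these suffice. This completes the induction.

\medskip\noindent\emph{Step 3: random subspaces avoid the sheets.}
Let the columns of $A_2,\dots,A_n$ be independent copies of $\sum_j2^{-j}\xi_je_j$, where the $\xi_j$ are independent standard normal variables. Let $\mathcal M$ be the product of $n-1$ unit spheres of $\R^N$, and let $k_0=\dim\mathcal M$. For $t\in\mathcal M$, the point $At=(A_2t_2,\dots,A_nt_n)\in E$ has independent Gaussian coordinates. Their variances are positive and do not depend on $t$.

Take a sheet of codimension $k>k_0$. Extend $\chi$ to a Lipschitz map on $E'$ and put $\pi(z,w')=z-\chi(w')$. Conditioning on the $E'$-component gives
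\[
\Prob(|\pi(At)|\le\eta)\le C\eta^k\qquad\text{for all }t\in\mathcal M,\ \eta>0 .
\]
Fix an $\eta$-net of $\mathcal M$ with $O(\eta^{-k_0})$ points. If $\max_i\|A_i\|\le L$ and $A\mathcal M$ meets the sheet, then $|\pi(At)|\le CL\eta$ at some point of the net. For fixed $L$, this has probability $O(\eta^{k-k_0})$. Let $\eta\to0$ and then $L\to\infty$. Almost surely, $A\mathcal M$ misses the sheet.

By step 2, almost surely $T(At)\ne0$ for all $t\in\mathcal M$. Compactness and multilinearity give \eqref{elliptic}.
\end{proof}

Weyl's differencing method turns \eqref{elliptic} into a small ball estimate that does not depend on the terms of lower degree.

\begin{lemma}\label{lem:smallball}
Let $\mathcal C\subset\cF_n$, $n\ge1$, be a compact set of indecomposable forms. For every $q\geq1$ there is $C$ such that
\[
\Prob(\|DF\|\le\eta)\le C\eta^q
\]
for all $\eta>0$ and all $F\in\cP_n$ with leading form in $\mathcal C$.
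\end{lemma}

\begin{proof}
For $n=1$, $DF$ is deterministic and bounded away from zero. Let $n\ge2$. By compactness, it suffices to treat leading forms $g$ close to a fixed $f\in\mathcal C$. Apply proposition \ref{prop:subspaces} to $f$ with $N\ge q(n-1)2^{n-1}$, and rescale so that $\|A_i\|^2\le1/n$. For $g$ close to $f$, inequality \eqref{elliptic} holds for $g$ with constant $c/2$.

Let $V$ be the sum of the ranges of the $A_i$, and split $W=(\xi,W')$ along $V\oplus V^\perp$. Given $W'$, we have $DF=\Phi(\xi)$. Here $\Phi$ is an $H$-valued polynomial of degree at most $n-1$, and its part of degree $n-1$ is $n\,g(\cdot,\xi,\dots,\xi)$.

Since $\sum_iA_iA_i^*\le\mathrm{Id}_V$, we may realize $\xi$ as $\xi_0+\sum_{i=2}^nA_it_i$. The $t_i$ are standard Gaussian vectors in $\R^N$, $\xi_0$ is Gaussian, and all are independent. Fix $W'$ and $\xi_0$. Let $\mathcal B$ be the set of $(t_2,\dots,t_n)$ for which $\|\Phi(\xi)\|\le\eta$, and let $b$ be its Gaussian measure.

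Take two independent copies $t_i^0,t_i^1$ of each $t_i$. By $n-1$ applications of the Cauchy--Schwarz inequality, with probability at least $b^{2^{n-1}}$ all the points $(t_2^{\omega_2},\dots,t_n^{\omega_n})$, $\omega\in\{0,1\}^{n-1}$, lie in $\mathcal B$. The alternating sum of the corresponding values of $\Phi$ is
\[
n!\,g\big(\cdot,A_2(t_2^1-t_2^0),\dots,A_n(t_n^1-t_n^0)\big).
\]
On that event we therefore have $\prod_i|t_i^1-t_i^0|\le C\eta$, so one factor is at most $(C\eta)^{1/(n-1)}$. It follows that $b^{2^{n-1}}\le C\eta^{N/(n-1)}$. Thus $b\le C\eta^q$ for $\eta\leq1$, uniformly in $W'$ and $\xi_0$. Integrating over these variables gives the claim.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:structure}]
As in \cite{ESS}, choose for each $k\ge1$ an algebraic basis $\mathcal G_k$ of a linear complement of the decomposable forms in $\cF_k$.

We first show that every $F\in\cP_n$ is a polynomial in finitely many of the variables $I_k(g)$, with $g\in\mathcal G_k$ and $k\le n$. Write its kernel of order $n$ as a finite sum $\sum_it_ig_i+\sum_jg_j'g_j''$, where $g_i\in\mathcal G_n$ and $g_j',g_j''$ have positive degrees. Omitting the orders of the integrals, \eqref{product} gives
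\[
F-\sum_it_iI(g_i)-\sum_jI(g_j')I(g_j'')\in\cP_{n-1}.
\]
The variables $I(g_j')$ and $I(g_j'')$ also lie in $\cP_{n-1}$. The assertion follows by induction on $n$.

It remains to show that any vector $G=(G^1,\dots,G^r)$ of distinct such variables is non-degenerate. The entries of $\gamma_G$ have all moments. By \cite[Lemma 2.3.1]{Nu}, it is therefore enough to prove
\begin{equation}\label{goal}
\sup_{|t|=1}\Prob\big(\|D(t\cdot G)\|\le\eta\big)=O(\eta^q)\quad\text{as }\eta\downarrow0,\text{ for every }q .
\end{equation}
Group the components by degree, so that $t\cdot G=\sum_{k\le n}t^{(k)}\cdot G^{(k)}$. Put $\eta_{n+1}=\eta$ and $\eta_k=\eta_{k+1}^{1/3}$. For small $\eta$ and any unit vector $t$, there is a largest $k$ with $|t^{(k)}|\ge\eta_k$. For $j>k$ we then have $|t^{(j)}|<\eta_j\le\eta_k^3$. Let
\[
F_t=|t^{(k)}|^{-1}\sum_{j\le k}t^{(j)}\cdot G^{(j)} .
\]
Its leading form is a linear combination, with a unit vector of coefficients, of finitely many fixed elements of $\mathcal G_k$. These combinations form a compact set of indecomposable forms.

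If $\|D(t\cdot G)\|\le\eta$ and $\sum_i\|DG^i\|\le1/\eta_k$, then $\|DF_t\|\le(\eta+\eta_k^2)/\eta_k\le2\eta_k$. By lemma \ref{lem:smallball} and Markov's inequality, the probability in \eqref{goal} is at most $C_q\eta_k^q$ for every $q$, uniformly in $t$. Since $\eta_k\le\eta^{3^{-n}}$, this proves \eqref{goal}.
\end{proof}

\section{Examples}\label{sec:ex}

The following examples illustrate the factors in \eqref{new} and the role of \eqref{K}. When $F$ depends on finitely many Gaussian variables, we take for $V$ their span. Then $S=\frac12R^2$, where $R$ is the radius, in the variable $\eps\xi$, at which $\eps^nF=1$.

\subsection{Second chaos and L\'evy's area}

Let $n=2$. Suppose that the largest eigenvalue $\lambda$ of $f_2$ is positive, with multiplicity $m$, and let $b$ be the projection of $f_1$ onto its eigenspace. Then $\Kmin$ is a sphere of dimension $m-1$, and
\[
c_1=\frac1{2\lambda},\qquad c_2=\frac{\|b\|}{2\lambda^{3/2}} .
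\]
Comparison with a non-central chi-square law gives $\kappa=0$, with $\alpha=m/2-1$ if $b=0$ and $\alpha=(m-3)/4$ otherwise; cf.\ \cite{Zo,Be}. Thus \eqref{old} is correct exactly when $m=1$. L\'evy's area has $m=2$ and $b=0$, in agreement with its density $1/\cosh(\pi x)$. This is case (II) of \cite{TW}, which is excluded in \cite{DFJV1}.

\subsection{A focal minimizer and a third exponential scale}

Let $(\xi_1,\xi_2)$ be a planar Brownian motion at time $1$, and put
\[
F=\xi_1^3+\tfrac32\xi_1\xi_2^2+\tfrac32\xi_1\xi_2 .
\]
By It\^o's formula, $F$ is a marginal of a diffusion with a scaling, with weights $(3,1,1)$. In terms of the polar angle $s$, the cubic part equals
\[
\tfrac32\cos s-\tfrac12\cos^3s=1-\tfrac38s^4+O(s^6)
\]
on the unit circle. So the minimizer $(1,0)$ is unique but degenerate, and $c_2=0$. The quadratic part equals $\frac32s+O(s^3)$ there. Solving for the radius gives
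\[
S(s,\eps)=\tfrac12+\tfrac18s^4-\tfrac12\eps s+O\big(s^6+\eps|s|^3+\eps^2s^2\big).
\]
The minimum is attained at $s\sim\eps^{1/3}$, where $\partial_s^2S\sim\frac32\eps^{2/3}$. Its value is $\frac12-\frac38\eps^{4/3}+O(\eps^2)$. Hence $\beta=\frac23$ and $\kappa=0$, and \eqref{alpha} gives
\[
p(x)\sim c_0\,x^{-5/9}\exp\big(-\tfrac12x^{2/3}+\tfrac38x^{2/9}\big).
\]
In the degenerate examples of \cite{TW,DFJV1}, only the algebraic factor changes. Here \eqref{old} is wrong by more than any power of $x$.

\subsection{Crossing minimizers and a logarithm}

Let $F=|\xi|^4-\xi_1^2\xi_2^2$, with $\xi$ standard normal in $\R^3$. Then $S=\frac12(1-\theta_1^2\theta_2^2)^{-1/2}$, and $\Kmin$ is the union of two great circles. The integral of $e^{-(S-1/2)/\eps^2}$ has order $\eps|\log\eps|$ near the two crossing points, and order $\eps$ elsewhere. Thus $\beta=\kappa=1$, and
\[
p(x)\sim c_0\,x^{-1/2}(\log x)\,e^{-\sqrt x/2}.
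\]

\subsection{The sign condition}\label{sec:gumbel}

Let $E_j=\frac12(\xi_{2j-1}^2+\xi_{2j}^2)$, $j\geq1$, with independent standard normal $\xi_i$. The $E_j$ are independent standard exponential variables. The sum
\[
F=-\sum_{j\ge1}\frac{E_j-1}{j}
\]
lies in the second chaos, and its leading form is non-positive. Since $\sum_{j\le N}E_j/j$ has the law of $\max_{j\le N}E_j$, we find
\[
\Prob(F>x)=\exp(-e^{x-\gamma}),
\]
where $\gamma$ is Euler's constant. So when \eqref{K} fails, $F$ can be unbounded above with a tail that is not of the form \eqref{new}.

\begin{thebibliography}{99}\small

\bibitem{AIL} E. Abi Jaber, C. Illand, S. Li, The quintic Ornstein--Uhlenbeck volatility model that jointly calibrates SPX \& VIX smiles, arXiv:2212.10917.

\bibitem{AH} T. Ananyan, M. Hochster, Small subalgebras of polynomial rings and Stillman's conjecture, J. Amer. Math. Soc. 33 (2020).

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, \emph{Singularities of Differentiable Maps}, Vol.~II, Birkh\"auser, 1988.

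\bibitem{BBN} D. Barilari, U. Boscain, R. W. Neel, Small-time heat kernel asymptotics at the sub-Riemannian cut locus, J. Differential Geom. 92 (2012).

\bibitem{BA} G. Ben Arous, M\'ethodes de Laplace et de la phase stationnaire sur l'espace de Wiener, Stochastics 25 (1988).

\bibitem{Be} R. Beran, Tail probabilities of noncentral quadratic forms, Ann. Statist. 3 (1975).

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{BKZ} V. I. Bogachev, E. D. Kosov, G. I. Zelenov, Fractional smoothness of distributions of polynomials and a fractional analog of the Hardy--Landau--Littlewood inequality, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{Bo} C. Borell, Tail probabilities in Gauss space, in Lecture Notes in Math. 644, Springer, 1978.

\bibitem{CMP} C. Cinti, S. Menozzi, S. Polidoro, Two-sided bounds for degenerate processes with densities supported in subsets of $\R^N$, arXiv:1203.4918.

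\bibitem{CM} R. Cluckers, D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, Duke Math. J. 156 (2011).

\bibitem{CLR} G. Comte, J.-M. Lion, J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, Illinois J. Math. 44 (2000).

\bibitem{DF} S. De Marco, P. K. Friz, Varadhan's formula, conditioned diffusions, and local volatilities, arXiv:1311.1545.

\bibitem{DFJV1} J.-D. Deuschel, P. K. Friz, A. Jacquier, S. Violante, Marginal density expansions for diffusions and stochastic volatility I: Theoretical foundations, Comm. Pure Appl. Math. 67 (2014).

\bibitem{DFJV2} J.-D. Deuschel, P. K. Friz, A. Jacquier, S. Violante, Marginal density expansions for diffusions and stochastic volatility II: Applications, Comm. Pure Appl. Math. 67 (2014).

\bibitem{ER} R. S. Ellis, J. S. Rosen, Laplace's method for Gaussian integrals with an application to statistical mechanics, Ann. Probab. 10 (1982).

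\bibitem{ESS} D. Erman, S. V Sam, A. Snowden, Big polynomial rings and Stillman's conjecture, Invent. Math. 218 (2019).

\bibitem{GT} B. Green, T. Tao, The distribution of polynomials over finite fields, with applications to the Gowers norms, Contrib. Discrete Math. 4 (2009).

\bibitem{HKP} E. Hashorva, D. Korshunov, V. I. Piterbarg, Asymptotic expansion of Gaussian chaos via probabilistic approach, Extremes 18 (2015).

\bibitem{HMP} R. Herry, D. Malicet, G. Poly, Superconvergence phenomenon in Wiener chaoses, Ann. Probab. 52 (2024).

\bibitem{Hi} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, Ann. of Math. 79 (1964).

\bibitem{IT} Y. Inahama, S. Taniguchi, Short time full asymptotic expansion of hypoelliptic heat kernel at the cut locus, arXiv:1603.01386.

\bibitem{Ja} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

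\bibitem{Ka} D. Kane, A structure theorem for poorly anticoncentrated polynomials of Gaussians and applications to the study of polynomial threshold functions, Ann. Probab. 45 (2017).

\bibitem{Ku} S. Kusuoka, On the absolute continuity of the law of a system of multiple Wiener integral, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 30 (1983).

\bibitem{KS} S. Kusuoka, D. W. Stroock, Precise asymptotics of certain Wiener functionals, J. Funct. Anal. 99 (1991).

\bibitem{La} R. Lata\l a, Estimates of moments and tails of Gaussian chaoses, Ann. Probab. 34 (2006).

\bibitem{LR} J.-M. Lion, J.-P. Rolin, Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles, Ann. Inst. Fourier 47 (1997).

\bibitem{NS} R. W. Neel, L. Sacchelli, Uniform, localized asymptotics for sub-Riemannian heat kernels and diffusions, arXiv:2012.12888.

\bibitem{Nu} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.

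\bibitem{Sc} W. M. Schmidt, The density of integer points on homogeneous varieties, Acta Math. 154 (1985).

\bibitem{Sh} I. Shigekawa, Derivatives of Wiener functionals and absolute continuity of induced measures, J. Math. Kyoto Univ. 20 (1980).

\bibitem{TW} S. Takanobu, S. Watanabe, Asymptotic expansion formulas of the Schilder type for a class of conditional Wiener functional integrations, in Pitman Res. Notes Math. Ser. 284, Longman, 1993.

\bibitem{Zo} V. M. Zolotarev, Concerning a certain probability problem, Theory Probab. Appl. 6 (1961).

\end{thebibliography}

\end{document}
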